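\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\link}{link}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbD}{\mathbb D}
\newcommand{\calD}{\mathcal D}
\newcommand{\fraM}{\mathfrak M}
\newcommand{\wH}{\widetilde H}

\begin{document}
\title[Pseudomanifolds without middle homology]
{The upper bound theorem for pseudomanifolds without middle homology}
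\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Kalai's upper bound conjecture for pseudomanifolds.
If every even-dimensional link of a $(d-1)$-dimensional pseudomanifold
is orientable and has no homology in its middle degree, then no face number
exceeds that of the cyclic $d$-polytope with the same number of vertices.
The singularities need not be isolated.
The proof carries a method for estimating multiplicities of Buchsbaum algebras
over to face rings which are not Buchsbaum.
We then determine when the number of facets attains the bound.
Finally, we show that the variant of the conjecture with intersection homology
in place of homology is false, even for normal pseudomanifolds.
\end{abstract}
\maketitle

\section{Introduction}

No triangulated sphere has more faces than the boundary of the corresponding
cyclic polytope. This paper asks how singular a space may be before that statement fails.

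\par \vspace{2mm}
Let $C(n,d)$ be the cyclic $d$-polytope with $n$ vertices.
A $(d-1)$-dimensional simplicial complex $\Delta$ with $n$ vertices
\textit{satisfies the upper bound theorem} if
\[
 f_{i}(\Delta)\le f_{i}(C(n,d)) \qquad (0\le i\le d-1),
\]
where $f_i$ counts the faces of dimension $i$.
In 1964, Klee \cite{Kl} proved this for Eulerian complexes with sufficiently many vertices.
McMullen \cite{Mc} proved it for polytopes in 1970, and in 1975 Stanley \cite{St}
proved it for homology spheres, whose face rings are Cohen--Macaulay.
In 1998, Novik \cite{No1} treated homology manifolds, whose face rings are Buchsbaum.
Her theorem covers all those of odd dimension, and the orientable ones of even dimension
whose middle Betti number is zero or suitably small.
Surfaces of positive genus show that some such restriction is needed.

Kalai conjectured that middle homology remains the only obstruction
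when singularities are allowed; see \cite{Ka1} and the discussion in \cite{HN}.

\begin{conj}[Kalai] \label{Kalai}
Let $\Delta$ be a pseudomanifold. Assume that every link of even dimension $2r\ge 2$,
including $\Delta$ itself if its dimension is even, is orientable and has vanishing
$r$th homology. Then $\Delta$ satisfies the upper bound theorem.
\end{conj}

The coefficients lie in an arbitrary field; in characteristic two, orientability is automatic.
In 2002, Hersh and Novik \cite{HN} verified the conjecture when $\dim\Delta$ is odd and the
singularities are isolated, by applying Novik's results to the links of the vertices.
As far as we know, it has remained open for isolated singularities in even dimension,
and for non-isolated singularities in either parity.
We prove it in general.
The conjecture is also stated with intersection homology in place of homology, that is,
for Witt spaces (cf.\ \cite{Ka2}). We disprove that version.

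\par \vspace{2mm}
Our starting point is a method from the theory of Buchsbaum rings.
Let $R$ be a Buchsbaum homogeneous algebra of dimension $d$, let
$Q=(\theta_1,\ldots,\theta_d)$ be generated by linear parameters, and put
$\Sigma(Q)=Q+\sum_i(\theta_1,\ldots,\widehat{\theta_i},\ldots,\theta_d):\theta_i$.
Goto \cite{Go} proved the formula
\begin{equation} \label{eq:Goto}
 e(R)=l(R/\Sigma(Q))+\sum_{j=1}^{d-1}\binom{d-1}{j-1}\,l(H_{\fraM}^j(R))
\end{equation}
for the multiplicity.
Goto and Yoshida \cite{GY} observed that the passage from $Q$ to $\Sigma(Q)$ is invisible
below a certain degree, so that the low degrees can be measured by counting monomials.
This gave them a sharp lower bound for $e(R)$ and a description of the extremal rings.

With a duality to control the high degrees, the same method gives an upper bound.
Let $R$ be the face ring of a connected orientable manifold of dimension $d-1=2r$
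with $H_r=0$. Then $R/\Sigma(Q)$ is Gorenstein with socle in degree $d$, and
$[\Sigma(Q)/Q]_j$ has dimension $\binom dj l(H^j_{\fraM}(R))$ for $j<d$; see \cite{NS,MNY}.
Hence \eqref{eq:Goto} and Poincar\'e duality give
\begin{equation} \label{eq:model}
 e(R)=2\sum_{j=0}^{r}\left\{\dim_k[R/\Sigma(Q)]_j+\binom{d-1}{j-1}l(H^j_{\fraM}(R))\right\}
 \le 2\sum_{j=0}^{r}\dim_k[R/Q]_j .
\end{equation}
By counting monomials, the right-hand side is at most $f_{d-1}(C(n,d))$.

In the singular case the local cohomology no longer has finite length, and both
\eqref{eq:Goto} and Poincar\'e duality are lost. We recover the inequality in
\eqref{eq:model} by inserting a complex $J$ between $R$ and its dualizing complex.
It absorbs half of the local cohomology, and the correction from $R$ to $J$ is again
invisible in low degrees, as is the correction from $R$ to the dual of $J$.

\par \vspace{2mm}
Section 2 collects the facts on pseudomanifolds and squarefree modules that we use.
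In Section 3 we construct $J$. The main point is that, under Kalai's hypothesis,
the complex which measures the failure of Poincar\'e duality splits as a direct sum.
In Section 4 we extend \eqref{eq:model} to singular complexes and to all face numbers,
and deduce the conjecture.

\par \vspace{2mm}\noindent
{\bf Corollary \ref{UBT} (Upper bound theorem).}
\textit{Let $\Delta$ be a pseudomanifold of dimension $d-1\ge2$ with $n$ vertices
which satisfies the hypothesis of Conjecture $\ref{Kalai}$.
Then $f_i(\Delta)\le f_i(C(n,d))$ for all $i$.}

\par \vspace{2mm}
The same proof gives the centrally symmetric upper bound theorem for these complexes
(Corollary \ref{CS}).
In Section 5 we study equality. For cyclic polytopes the result reads as follows.

\par \vspace{2mm}\noindent
{\bf Theorem \ref{Char} (Characterization of equality).}
\textit{For $\Delta$ as above, $f_{d-1}(\Delta)=f_{d-1}(C(n,d))$ if and only if
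any $\lfloor d/2\rfloor$ vertices form a face and $\Delta$ is a homology sphere
$(d$ odd$)$ or a homology manifold $(d$ even$)$.}

\par \vspace{2mm}
Section 6 contains examples. The last of them settles the intersection homology version.

\par \vspace{2mm}\noindent
{\bf Theorem \ref{Witt} (A counterexample among Witt spaces).}
\textit{For each $n\ge 11$ there is a normal orientable Witt space of dimension $4$ with
vanishing middle intersection homology, which has a triangulation with $n$ vertices and
$f_4(C(n,5))+4$ facets.}

\par \vspace{2mm}
We have no such example of odd dimension; see Question \ref{Odd}.

\medskip
\section{Preliminaries}

Let $k$ be a field. All homology has coefficients in $k$.
Our hypotheses and conclusions are preserved by field extension, so we assume that $k$ is infinite.
Simplicial complexes are finite and have their vertices in $[n]=\{1,\ldots,n\}$.
The empty set is a face, and $\link_\Delta\emptyset=\Delta$.

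A complex $\Delta$ of dimension $d-1$ is a \textit{pseudomanifold} if all its facets have
$d$ elements and each face with $d-1$ elements lies in exactly two facets.
We impose no connectivity condition.
An \textit{orientation} of $\Delta$ is a $(d-1)$-cycle $\mu=\sum_\sigma\mu_\sigma\sigma$
with $\mu_\sigma\ne0$ for every facet $\sigma$. It induces an orientation of every link.
A pure complex is a \textit{homology manifold} if the link of each nonempty face has the
homology of a sphere of the same dimension as the link. It is a
\textit{homology sphere} if this also holds for the empty face.

\begin{defn} \label{K-defn}
A pseudomanifold $\Delta$ satisfies \textit{condition} (K) if, for every face $F$
whose link has even dimension $2r\ge2$, the link is orientable and
$\wH_r(\link_\Delta F)=0$.
\end{defn}

Condition (K) passes to links.
Let $S=k[x_1,\ldots,x_n]$, and let $k[\Delta]=S/I_\Delta$ be the face ring.
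If $\dim\Delta=d-1$, then the multiplicity of $k[\Delta]$ is $f_{d-1}(\Delta)$.
Write its Hilbert series as $\sum_{j=0}^d h_j(\Delta)t^j/(1-t)^d$. Then
\begin{equation} \label{eq:fh}
 f_{i-1}(\Delta)=\sum_{j=0}^{i}\binom{d-j}{i-j}h_j(\Delta).
\end{equation}
If $\Delta$ is a homology sphere, then $h_j(\Delta)=h_{d-j}(\Delta)$; see \cite[Chapter 5]{BH}.

\par \vspace{2mm}
Give $S$ its $\bbZ^n$-grading, and identify a subset $F\subseteq[n]$ with its indicator vector.
Put
\[
 x_F=\prod_{i\in F}x_i,\qquad P_F=S/(x_i: i\notin F),\qquad E_F=x_FP_F\cong P_F(-F).
\]
A finitely generated $\mathbb N^n$-graded module $M$ is \textit{squarefree} if
$x_i\colon M_a\to M_{a+e_i}$ is bijective whenever $a_i\ge1$.

\begin{fact}[Yanagawa \cite{Ya1}] \label{Sq}
Squarefree modules are closed under kernels, cokernels and extensions of $\bbZ^n$-graded modules.
A squarefree module $M$ has a finite filtration whose factors are among the $E_F$,
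and $E_F$ occurs $\dim_kM_F$ times.
\end{fact}

Let $\calD$ be the full subcategory of the bounded derived category of finitely generated
$\bbZ^n$-graded $S$-modules whose objects have squarefree cohomology.
It is triangulated, and $\Hom$ will denote its morphisms, which have degree zero.
By Fact \ref{Sq}, an object $X$ is an iterated extension of those $E_F[-p]$ for which
$H^p(X)_F\ne0$. So a cohomological functor which vanishes on these objects vanishes on $X$.
We refer to this argument as \textit{d\'evissage}.

Fix an integer $d$, and put
\[
 \bbD X=\RHom_S(X,\omega_S)[n-d],\qquad \omega_S=S(-1,\ldots,-1).
\]
Then $\bbD\bbD X\cong X$. The Koszul resolution of $E_F$ gives
\begin{equation} \label{eq:DE}
 \bbD E_F\cong P_F[\,|F|-d\,],
\end{equation}
so $\bbD$ is a duality of $\calD$.

\begin{fact}[see {\cite{Ya2}, \cite[Section 5.7]{BH}}] \label{Dualizing}
Let $\dim\Delta=d-1$ and $R=k[\Delta]$. Then $\bbD R$ is represented by the complex
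\[
 0\to I^0\to I^1\to\cdots\to I^d\to0,\qquad I^p=\bigoplus_{F\in\Delta,\ |F|=d-p}P_F,
\]
whose maps are the natural surjections with the signs of the simplicial boundary.
In particular, $H^p(\bbD R)_F=0$ for $F\notin\Delta$, and
\[
 H^p(\bbD R)_F\cong\wH_{d-1-|F|-p}(\link_\Delta F)\qquad(F\in\Delta).
\]
\end{fact}

It follows that the morphisms $R\to\bbD R$ correspond to the $(d-1)$-cycles of $\Delta$.
The cycle $\mu$ gives the map $R\to I^0$, $f\mapsto(\mu_\sigma f|_\sigma)_\sigma$,
which we also call $\mu$.
If $\Delta$ is a pseudomanifold, then $\mu$ is an orientation if and only if this morphism
becomes an isomorphism at every minimal prime of $R$.
Since $\bbD$ commutes with localization, the dual $\bbD\mu\colon R\to\bbD R$
of an orientation is again an orientation.

\medskip
\section{Splitting the defect of duality}

Let $\Delta$ be a pseudomanifold of dimension $d-1$ with an orientation $\mu$, and put $R=k[\Delta]$.
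The cone of $\mu\colon R\to\bbD R$ is zero when $\Delta$ is a homology sphere.
In general we sort its cohomology according to the distance from the middle degree of a link.

\begin{defn} \label{weight-defn}
For $p\in\bbZ$ and $F\subseteq[n]$, put
\[
 w(p,F)=2p-(d-1-|F|).
\]
The \textit{weights} of $X\in\calD$ are the numbers $w(p,F)$ with $H^p(X)_F\ne0$.
We call $X$ \textit{positive} (resp.\ \textit{negative}) if all its weights are positive
(resp.\ negative). We also put $X^\vee=(\bbD X)[1]$.
\end{defn}

The weights of $X[s]$ are those of $X$ decreased by $2s$, and $X^{\vee\vee}\cong X$.
An extension of positive objects is positive, and likewise for negative ones.
The aim of this section is the following theorem.

\begin{thm} \label{Approx}
Suppose that $\Delta$ satisfies condition {\rm (K)}. Then $\mu$ has a factorization
\[
 R\xrightarrow{\ \alpha\ }J\xrightarrow{\ \beta\ }\bbD R
\]
in $\calD$ with the following properties.
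\begin{enumerate}
\item The cones of $\alpha\colon R\to J$ and of $\bbD\beta\colon R\to\bbD J$ are both positive.
\item The cohomology of $J$ is supported on $\Spec R$, and $H^0(J)\cong R$.
\end{enumerate}
\end{thm}

We need two lemmas. Both use the Koszul resolution of $E_F$, whose $s$th term is the sum of
the modules $S(-(F\cup U))$ over the $s$-element subsets $U$ of $[n]\setminus F$.
For $X\in\calD$ it gives a spectral sequence
\begin{equation} \label{eq:SS}
 \mathsf E_1^{s,q}=\bigoplus_{|U|=s}H^q(X)_{F\cup U}
 \ \Longrightarrow\ \Hom(E_F[-s-q],X).
\end{equation}
The edge map $\Hom(E_F[-p],X)\to H^p(X)_F$ is evaluation at the generator $x_F$.

\begin{lemma} \label{Orth}
Let $X,Y\in\calD$.
\begin{enumerate}
\item If $X$ is negative and $Y$ is positive, then $\Hom(X,Y[s])=0$ for all $s\le0$.
\item If $\Hom(X,Y^\vee[s])\ne0$, then $-2s$ is the sum of a weight of $X$ and a weight of $Y$.
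\item If $Y$ is positive, then $Y^\vee$ is negative.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As $Y[s]$ is positive for $s\le 0$, we may take $s=0$.
By d\'evissage we may take $X=E_F[-p]$ with $w(p,F)<0$.
The terms of \eqref{eq:SS} which contribute to $\Hom(X,Y)$ are the spaces
$H^{p-|U|}(Y)_{F\cup U}$. They vanish, because
$w(p-|U|,F\cup U)=w(p,F)-|U|<0$.

(2) By d\'evissage we may take $X=E_F[-p]$ and $Y=E_G[-q]$. By \eqref{eq:DE},
\begin{equation} \label{eq:vee}
 Y^\vee\cong P_G[-q'],\qquad q'=d-1-|G|-q.
\end{equation}
Apply \eqref{eq:SS} to the module $P_G$. Only the row of cohomological degree zero occurs.
It vanishes unless $F\subseteq G$, and then it is the augmented cochain complex of the
simplex on $G\setminus F$. Hence $\Hom(E_F,P_G[t])\ne0$ only if $F=G$ and $t=0$.
So $\Hom(X,Y^\vee[s])\ne0$ forces $F=G$ and $p-q'+s=0$. In that case
\[
 w(p,F)+w(q,G)=2(p+q+|G|-d+1)=2(p-q')=-2s.
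\]

(3) Again we may take $Y=E_G[-q]$. By \eqref{eq:vee}, the weights of $Y^\vee$ are the numbers
$w(q',G')=-w(q,G)-|G\setminus G'|$ with $G'\subseteq G$. These are negative.
\end{proof}

\begin{lemma} \label{Trunc}
If $0$ is not a weight of $X\in\calD$, then there is a distinguished triangle
$X_-\to X\to X_+\to X_-[1]$ with $X_-$ negative and $X_+$ positive.
\end{lemma}

\begin{proof}
We use induction on $\sum_{p,F}\dim_kH^p(X)_F$. If $X$ is positive, take $X_-=0$.
Otherwise choose $(p,F)$ with $H^p(X)_F\ne0$ and $w(p,F)<0$, and with $|F|$ as large as possible.

The differentials of \eqref{eq:SS} which start at $H^p(X)_F$ end in subquotients of sums of
spaces $H^{p+1-s}(X)_{F\cup U}$ with $s=|U|\ge1$. We have
\[
 w(p+1-s,F\cup U)=w(p,F)+2-s\le0 .
\]
Such a space vanishes by hypothesis if this number is zero, and by the choice of $F$ if it is negative.
Therefore the edge map is surjective, and there is a morphism $E_F[-p]\to X$
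which sends $x_F$ to a nonzero element of $H^p(X)_F$.
The induced map $E_F\to H^p(X)$ is injective, since $H^p(X)$ is squarefree.

The cone $X'$ of this morphism has the same cohomology as $X$, except that
$H^p(X')=H^p(X)/E_F$. By induction there is a triangle $X'_-\to X'\to X'_+$.
Put $X_+=X'_+$, and let $X_-$ be the fiber of $X\to X'\to X'_+$.
By the octahedral axiom, $X_-$ is an extension of $X'_-$ by $E_F[-p]$. So it is negative.
\end{proof}

If the hypothesis holds for the dual as well, the triangle splits.

\begin{prop} \label{Split}
Suppose that $0$ is a weight of neither $C$ nor $C^\vee$.
Then $C\cong C_+\oplus C_-$, where both $C_+$ and $(C_-)^\vee$ are positive.
\end{prop}

\begin{proof}
Apply Lemma \ref{Trunc} to $C$ and to $B=C^\vee$, and dualize the second triangle.
With $N=(B_+)^\vee$ we obtain distinguished triangles
\[
 C_-\xrightarrow{\ u\ }C\longrightarrow C_+\xrightarrow{\ \varepsilon\ }C_-[1],
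 \qquad
 N\xrightarrow{\ u'\ }C\longrightarrow(B_-)^\vee\longrightarrow N[1].
\]
The object $N$ is negative by Lemma \ref{Orth}(3).

Let $Y$ be any negative object, and let $s\in\{0,-1\}$.
Then $\Hom(Y,C_+[s])=0$ by Lemma \ref{Orth}(1).
Also $\Hom(Y,(B_-)^\vee[s])=0$ by Lemma \ref{Orth}(2), since a sum of two negative
weights cannot equal $-2s\ge0$.
Hence $u$ and $u'$ induce bijections
\[
 \Hom(Y,C_-)\cong\Hom(Y,C)\cong\Hom(Y,N).
\]
They are natural in $Y$, and $C_-$ and $N$ are themselves negative.
So $C_-\cong N$ by Yoneda's lemma. In particular, $(C_-)^\vee\cong B_+$ is positive.

Now $\varepsilon$ belongs to $\Hom(C_+,(B_+)^\vee[1])$.
This group is zero by Lemma \ref{Orth}(2), since a sum of two positive weights cannot equal $-2$.
Thus the first triangle splits.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{Approx}$]
Let $C$ be the cone of $\mu$. The map $R\to I^0$ is injective, because $\Delta$ is pure
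and every $\mu_\sigma$ is nonzero. Hence
\[
 H^p(C)=0\ \ (p<0),\qquad H^0(C)=H^0(\bbD R)/R,\qquad H^p(C)=H^p(\bbD R)\ \ (p>0).
\]
If $F\in\Delta$ and $|F|\ge d-1$, then $H^0(\bbD R)_F$ has dimension one, since $\Delta$
is a pseudomanifold. It follows that
\begin{equation} \label{eq:H0}
 H^0(C)_F=0\qquad\text{whenever }|F|\ge d-1 .
\end{equation}

We claim that $0$ is not a weight of $C$.
Let $F\in\Delta$ and $w(p,F)=0$, so that $\dim\link_\Delta F=2p$.
If $p\le0$, then $H^p(C)_F=0$ by the above.
If $p\ge1$, then $H^p(C)_F\cong\wH_p(\link_\Delta F)$ by Fact \ref{Dualizing},
and this vanishes by (K). This proves the claim.
Moreover, $C^\vee$ is the cone of the orientation $\bbD\mu$, so the claim applies to $C^\vee$ too.

By Proposition \ref{Split}, $C\cong C_+\oplus C_-$.
Let $\beta\colon J\to\bbD R$ be the fiber of the composite
$\bbD R\to C\to C_-$, where the second map is the projection.
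The octahedral axiom gives a morphism $\alpha\colon R\to J$ with $\beta\alpha=\mu$ whose cone is $C_+$.
Dualizing the triangle $J\to\bbD R\to C_-$ shows that the cone of $\bbD\beta$ is $(C_-)^\vee$.
This proves (1).

The cohomology of $C_+$ is a direct summand of that of $C$.
So it is supported on $\Spec R$, and $H^{-1}(C_+)=0$.
If $w(0,F)>0$, then $|F|\ge d$, so $H^0(C_+)=0$ by \eqref{eq:H0}.
Now (2) follows from the triangle $R\to J\to C_+$.
\end{proof}

\begin{remark} \label{Credit}
Lemma \ref{Trunc} is a version of the middle perverse truncation of \cite{BBD}
for the stratification by open simplices.
The idea that the vanishing of middle groups produces a self-dual object between the constant
sheaf and the dualizing complex is due to Goresky--MacPherson \cite{GM} and Siegel \cite{Si}.
Their construction keeps the cohomology below the middle degree.
We keep the cohomology \textit{above} it, which is possible only because of the splitting.
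\end{remark}

\medskip
\section{Upper bounds on multiplicities and face numbers}

From now on we use the total $\bbZ$-grading.
Choose linear forms $\theta_1,\ldots,\theta_d\in S$ such that every square minor of their
$d\times n$ coefficient matrix is nonzero.
They form a system of parameters of the face ring of any $(d-1)$-dimensional complex,
and part of one if the dimension is larger.
For $R=k[\Delta]$ we put
\[
 Q=(\theta_1,\ldots,\theta_d)R,\qquad h'_j=\dim_k[R/Q]_j .
\]
The following theorem extends the inequality in \eqref{eq:model}.

\begin{thm} \label{Ineq}
Let $d=2r+1\ge3$, and let $\Delta$ be a pseudomanifold of dimension $d-1$ which satisfies {\rm (K)}.
Then
\[
 f_{i-1}(\Delta)\le\sum_{j=0}^{i}\binom{d-j}{i-j}\,h'_{\min\{j,\,d-j\}}\qquad(1\le i\le d).
\]
In particular, $e(R)\le2(h'_0+\cdots+h'_r)$.
\end{thm}

Since $\dim\Delta$ is even, (K) provides an orientation $\mu$. Take $J$ as in Theorem \ref{Approx}.
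Let $K_i$ be the Koszul complex of $\theta_1,\ldots,\theta_i$ over $S$,
placed in cohomological degrees $-i,\ldots,0$, and write $K=K_d$. Put
\[
 b_j=\dim_kH^0(K\otimes J)_j .
\]
The first lemma is our counterpart of the comparison of $\Sigma(Q)$ with $Q$ in low degrees
in \cite[Theorem 3.2]{GY}.

\begin{lemma} \label{Low}
We have $b_j\le h'_{\min\{j,\,d-j\}}$ for all $j\in\bbZ$.
In particular, $b_j=0$ unless $0\le j\le d$.
\end{lemma}

\begin{proof}
We first show that a positive object $Z$ satisfies
\begin{equation} \label{eq:invisible}
 H^0(K\otimes Z)_j=0\qquad(j\le r).
\end{equation}
By d\'evissage we may take $Z=E_F[-p]$ with $2p+|F|\ge d$.
Then $H^0(K\otimes Z)$ is the $p$th Koszul homology of $E_F$.
It is zero if $p<0$, and otherwise it is a subquotient of a sum of copies of $E_F(-p)$.
So it lives in degrees at least $p+|F|\ge d/2>r$. This proves \eqref{eq:invisible}.

We have $H^0(K\otimes R)=R/Q$.
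By \eqref{eq:invisible} and Theorem \ref{Approx}(1), both maps
\[
 [R/Q]_j\longrightarrow H^0(K\otimes J)_j,\qquad
 [R/Q]_j\longrightarrow H^0(K\otimes\bbD J)_j
\]
are surjective for $j\le r$. The first gives the assertion for $j\le r$.

For the remaining degrees we use duality. The self-duality of the Koszul complex gives
$\bbD(K\otimes J)\cong(K\otimes\bbD J)(d)[-d]$.
By Theorem \ref{Approx}(2), $K\otimes J$ has cohomology of finite length.
Hence $H^d(\bbD(K\otimes J))$ is the graded $k$-dual of $H^0(K\otimes J)$, by local duality.
Thus
\[
 b_j=\dim_kH^0(K\otimes\bbD J)_{d-j}.
\]
If $j\ge r+1$, then $d-j\le r$, and the second surjection gives $b_j\le h'_{d-j}$.
\end{proof}

Let $A=k[\theta_1,\ldots,\theta_d]\subseteq S$.
The cohomology of $J$ is finitely generated over $A$.
So, as a complex of graded $A$-modules, $J$ is quasi-isomorphic to a minimal complex
$L^\bullet$ of finitely generated graded free modules.
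Since $L^0\otimes_Ak\cong H^0(K\otimes J)$, we have
\begin{equation} \label{eq:L0}
 L^0\cong\bigoplus_{j=0}^dA(-j)^{b_j}.
\end{equation}

\begin{lemma} \label{Count}
For $1\le i\le d$ we have $f_{i-1}(\Delta)\le\sum_{j=0}^i\binom{d-j}{i-j}b_j$.
\end{lemma}

\begin{proof}
Put $V=H^0(K_{i-1}\otimes J)_i$.
It is a subquotient of the degree $i$ part of $L^0/(\theta_1,\ldots,\theta_{i-1})L^0$.
The ring $A/(\theta_1,\ldots,\theta_{i-1})$ is a polynomial ring in $d-i+1$ variables.
So \eqref{eq:L0} shows that $\dim_kV\le\sum_{j=0}^i\binom{d-j}{i-j}b_j$.
It remains to prove that $\dim_kV\ge f_{i-1}(\Delta)$.

For each face $G$ with $i$ elements choose a facet $\sigma(G)\supseteq G$.
Composing $\beta$ with the projection $I^\bullet\to I^0$ and with the surjections
$P_{\sigma(G)}\to P_G$, we get a morphism $J\to\bigoplus_GP_G$.
Its composite with $\alpha$ sends $f\in R$ to $(\mu_{\sigma(G)}f|_G)_G$.
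Applying $H^0(K_{i-1}\otimes-)_i$ gives
\[
 [R/(\theta_1,\ldots,\theta_{i-1})]_i\longrightarrow V\longrightarrow
 \bigoplus_G\,[P_G/(\theta_1,\ldots,\theta_{i-1})]_i .
\]
By the choice of the linear forms, $P_G/(\theta_1,\ldots,\theta_{i-1})\cong k[t]$,
and each variable $x_v$ with $v\in G$ maps to a nonzero multiple of $t$.
So the right-hand side has dimension $f_{i-1}(\Delta)$.
The monomial $x_G$ has a nonzero image in the summand of $G$, and image zero in all the others.
Hence the composite is surjective, and $\dim_kV\ge f_{i-1}(\Delta)$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{Ineq}$]
Combine Lemmas \ref{Low} and \ref{Count}. The last assertion is the case $i=d$.
\end{proof}

The numbers $h'_j$ can be bounded inside any Cohen--Macaulay complex which contains $\Delta$.

\begin{thm} \label{Main}
Let $d\ge3$, and let $\Gamma$ be a Cohen--Macaulay complex of dimension at least $d-1$.
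Let $\Lambda\subseteq\Gamma$ be a homology sphere of dimension $d-1$ which contains every
face of $\Gamma$ with at most $\lfloor d/2\rfloor$ elements.
If $\Delta\subseteq\Gamma$ is a pseudomanifold of dimension $d-1$ which satisfies {\rm (K)}, then
\[
 f_i(\Delta)\le f_i(\Lambda)\qquad(0\le i\le d-1).
\]
\end{thm}

\begin{proof}
{\bf Case 1.} $d=2r+1$.
The forms $\theta_1,\ldots,\theta_d$ are a regular sequence on $k[\Gamma]$,
and $k[\Gamma]$ agrees with $k[\Lambda]$ in degrees at most $r$.
Comparing Hilbert series gives
$\dim_k[k[\Gamma]/(\theta_1,\ldots,\theta_d)]_j=h_j(\Lambda)$ for $j\le r$.
Since $R$ is a quotient of $k[\Gamma]$, we get $h'_j\le h_j(\Lambda)$ for $j\le r$.
The symmetry of $h(\Lambda)$ now gives
\begin{equation} \label{eq:hh}
 h'_{\min\{j,\,d-j\}}\le h_j(\Lambda)\qquad(0\le j\le d).
\end{equation}
The assertion follows from Theorem \ref{Ineq} and \eqref{eq:fh}.

{\bf Case 2.} $d$ is even.
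As in \cite{HN}, we sum over the vertex links.
Every vertex $v$ of $\Delta$ is a vertex of $\Lambda$, which settles $i=0$.
The links of $v$ in $\Gamma$, $\Lambda$ and $\Delta$ satisfy the hypotheses with $d-1$ in place of $d$,
because $\lfloor(d-1)/2\rfloor=d/2-1$. By Case 1, for $i\ge1$,
\begin{equation} \label{eq:links}
 (i+1)f_i(\Delta)=\sum_{v\in\Delta}f_{i-1}(\link_\Delta v)
 \le\sum_{v\in\Lambda}f_{i-1}(\link_\Lambda v)=(i+1)f_i(\Lambda).
\end{equation}
This completes the proof.
\end{proof}

We can now prove Conjecture \ref{Kalai}. It is trivial in dimension at most one.

\begin{cor} \label{UBT}
Let $\Delta$ be a pseudomanifold of dimension $d-1\ge2$ with $n$ vertices which satisfies {\rm (K)}.
Then $f_i(\Delta)\le f_i(C(n,d))$ for all $i$.
\end{cor}

\begin{proof}
We have $n\ge d+1$. Let $\Gamma$ be the full simplex on $[n]$, and let $\Lambda$ be the boundary
complex of $C(n,d)$, in which any $\lfloor d/2\rfloor$ vertices form a face. Apply Theorem \ref{Main}.
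\end{proof}

A complex is \textit{centrally symmetric} if it has a simplicial involution which fixes no nonempty face.
For $m\ge d$, Novik and Zheng \cite{NZ} constructed a centrally symmetric $(d-1)$-sphere
$\Lambda(m,d)$ with $2m$ vertices in which any $\lfloor d/2\rfloor$ vertices,
no two of them antipodal, form a face.

\begin{cor} \label{CS}
Let $\Delta$ be a centrally symmetric pseudomanifold of dimension $d-1\ge2$ with $2m$ vertices
which satisfies {\rm (K)}. Then $f_i(\Delta)\le f_i(\Lambda(m,d))$ for all $i$.
\end{cor}

\begin{proof}
No edge joins antipodal vertices. So $m\ge d$, and both complexes lie in the boundary complex
$\Gamma$ of the $m$-dimensional cross-polytope. Apply Theorem \ref{Main}.
\end{proof}

For spheres this bound is due to Adin and Stanley (see \cite{NZ}).
Results for manifolds are in \cite{No2}.

\medskip
\section{Characterization}

We keep the notation of the previous section.
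The next theorem shows that a singular complex never attains the bound on the number of facets.

\begin{thm} \label{Char}
Let $\Gamma$, $\Lambda$ and $\Delta$ be as in Theorem $\ref{Main}$.
The following are equivalent.
\begin{enumerate}
\item $f_{d-1}(\Delta)=f_{d-1}(\Lambda)$.
\item $f_i(\Delta)=f_i(\Lambda)$ for all $i$.
\item $\Delta$ contains every face of $\Gamma$ with at most $\lfloor d/2\rfloor$ elements,
and it is a homology sphere if $d$ is odd, and a homology manifold if $d$ is even.
\end{enumerate}
\end{thm}

\begin{proof}
$(2)\Longrightarrow(1)$ is trivial.

$(3)\Longrightarrow(2)$:
If $d$ is odd, the roles of $\Delta$ and $\Lambda$ in Theorem \ref{Main} can be exchanged.
If $d$ is even, the two complexes have the same vertices, and the odd case applies to their
vertex links. So equality holds in \eqref{eq:links}.

$(1)\Longrightarrow(3)$:
Assume first that $d$ is odd. By Theorem \ref{Approx}(2), $R\cong H^0(L^\bullet)$ as graded $A$-modules.
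By \eqref{eq:L0}, Lemma \ref{Low} and \eqref{eq:hh},
\[
 f_{d-1}(\Delta)=\rank_AR\le\rank_AL^0=\sum_jb_j\le\sum_jh_j(\Lambda)=f_{d-1}(\Lambda).
\]
Under (1), both inequalities are equalities.
The first then shows that the maps $L^{-1}\to L^0$ and $L^0\to L^1$ have rank zero.
They are maps of free modules over a domain, so they vanish.
Thus $R\cong L^0$ is free over $A$, which means that $R$ is Cohen--Macaulay,
and $h_j(\Delta)=b_j$ for all $j$.
The second equality gives $b_j=h_j(\Lambda)$.
Hence $\Delta$ and $\Lambda$ have the same face numbers, and so $\Delta$ contains the required
faces of $\Gamma$.

By Reisner's criterion, every link in $\Delta$ has reduced homology only in its top degree.
A link of positive dimension is Cohen--Macaulay, so any two of its facets are joined by a chain
of facets meeting in codimension one. As it is also an orientable pseudomanifold,
its top homology has dimension one. Links of dimension zero consist of two points.
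Therefore $\Delta$ is a homology sphere.

Now let $d$ be even. Under (1), equality holds in \eqref{eq:links} for $i=d-1$.
So every vertex $v$ of $\Gamma$ belongs to $\Delta$, and $\link_\Delta v$ has as many facets as
$\link_\Lambda v$. By the odd case, $\link_\Delta v$ is a homology sphere which contains every
face of $\link_\Gamma v$ with at most $d/2-1$ elements. This gives (3).
\end{proof}

\medskip
\section{Examples}

We first illustrate condition (K), and then turn to intersection homology.

\subsection{The scope of condition (K)}

The singular set may have large dimension.

\begin{exam} \label{Join}
Let $l\ge4$ and $0\le s\le l-4$, put $M=S^1\times S^{l-1}$, and let $\Delta$ be any
triangulation of the join $M*S^s$. It is an orientable pseudomanifold whose singular set is $S^s$.
The homology of the link of a nonempty face is determined by the local homology at an
interior point of that face.
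So a link is either a homology sphere or has the homology of the $t$-fold suspension of $M$,
where $t=s+1-|F|\le l-3$ and $F$ is the face in question.
In the latter case its dimension is $t+l$, and its reduced homology lies in the degrees
$t+1$, $t+l-1$ and $t+l$. None of these equals $(t+l)/2$.
Hence $\Delta$ satisfies (K), and Corollary \ref{UBT} applies.
The ring $k[\Delta]$ is not Buchsbaum. If $l$ is even, then $\Delta$ is not Eulerian either.
\end{exam}

Neither half of (K) can be dropped.

\begin{exam} \label{Surfaces}
The six-vertex projective plane has vanishing first rational homology but is not orientable
over $\mathbb Q$. It has $10$ triangles, while $f_2(C(6,3))=8$.
The seven-vertex torus is orientable and has $14$ triangles, while $f_2(C(7,3))=10$.
\end{exam}

\subsection{The case of intersection homology}

Write $IH$ for intersection homology with lower middle perversity.
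A pseudomanifold is a \textit{Witt space} if $IH_r$ vanishes for the link of every nonempty face
whose link has dimension $2r\ge2$; see \cite{Si}.
The second version of Kalai's conjecture asserts the upper bound theorem for orientable Witt spaces
whose own middle intersection homology vanishes.

This is easily false for pinched spaces. Identifying two distant vertices of a triangulated $2$-sphere
gives such a space with $n$ vertices and $2n-2$ triangles.
So one should assume that the pseudomanifold is \textit{normal}, meaning that all links of positive
dimension are connected. A normal orientable Witt space of dimension at most three is a manifold.
The assertion fails in the next dimension.

\begin{thm} \label{Witt}
For each $n\ge11$ there is a normal orientable pseudomanifold $X$ of dimension $4$ with $n$ vertices
which has the following properties.
\begin{enumerate}
\item $X$ is a PL manifold away from one vertex, and it is a Witt space.
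\item $IH_2(X)=0$.
\item $f_4(X)=f_4(C(n,5))+4$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $m=n-3\ge8$, and label the vertices of $C(m,4)$ by $\bbZ/m\bbZ$.
Its facets are the unions of two disjoint pairs of the form $\{i,i+1\}$, and there are $m(m-3)/2$ of them.
Among them are the sets $T_i=\{i,i+1,i+2,i+3\}$. Note that $T_1\cap T_5=\emptyset$.
Let $\Omega$ be the suspension of the boundary of $C(m,4)$, with apexes $a$ and $b$.
It is a PL $4$-sphere with $m(m-3)$ facets.
Let $U\subseteq\Omega$ be generated by the following cyclic list of $m+2$ facets,
where $aT$ stands for $\{a\}\cup T$:
\[
 aT_1,\ aT_2,\ \ldots,\ aT_5,\ bT_5,\ bT_6,\ \ldots,\ bT_m,\ bT_1 .
\]
Consecutive members share a tetrahedron, and every vertex of $\Omega$ belongs to $U$.

\par \vspace{1mm}\noindent
{\bf Claim.} The members of the list which contain a given nonempty face of $U$ form a proper arc.
\par \vspace{1mm}
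For a vertex this is clear, and the arc of a vertex in $\bbZ/m\bbZ$ has at most five members.
If two arcs have a disconnected intersection, then each contains both ends of the other,
and their sizes add up to at least $m+4\ge12$.
This excludes two vertices of $\bbZ/m\bbZ$.
It excludes such a vertex together with $a$ or $b$, since $T_1\cap T_5=\emptyset$.
The arcs of $a$ and $b$ are disjoint. So the claim holds for edges.
For a larger face, fix one of its vertices. We then intersect subarcs of the proper arc of that vertex,
and the result is an arc. This proves the claim.

By the claim, the link in $U$ of each vertex is a chain of tetrahedra, each attached to the previous one
along a triangle and having a new vertex. So it is a PL ball.
Hence $U$ is a PL manifold, and all its vertices lie on $\partial U$.
Only consecutive members of the list share a tetrahedron, so $\partial U$ has $3(m+2)$ facets.
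Two tetrahedra in the same or in consecutive members have a common vertex, so $\partial U$ is connected.

Let $N$ be generated by the facets of $\Omega$ outside $U$.
The closure of the complement of a PL $3$-ball in a PL $3$-sphere is a ball \cite[Corollary 3.13]{RS}.
So $N$ is a PL manifold with boundary $\partial U$. It is orientable, and it is connected because
$\Omega$ and $\partial U$ are. Take a new vertex $v$, and put
\[
 X=N\cup(v*\partial U).
\]
Then $X$ is a normal orientable pseudomanifold with $m+3=n$ vertices.
The link of $v$ is the closed $3$-manifold $\partial U$, and the link of every other nonempty face is a sphere.
This proves (1).

For an isolated singularity of this kind, $IH_2(X)$ is the image of
$H_2(N)\to H_2(N,\partial N)$; see \cite{GM}.
By excision $H_2(N,\partial N)\cong H_2(\Omega,U)$, so this map factors through $H_2(\Omega)=0$.
This proves (2). Finally,
\[
 f_4(X)=m(m-3)-(m+2)+3(m+2)=m(m-1)+4,
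\]
whereas $f_4(C(n,5))=2\binom{n-3}{2}=m(m-1)$. This proves (3).
\end{proof}

For $n=11$ the complex $X$ has $60$ facets, against $56$ for the cyclic polytope.
It does not contradict Corollary \ref{UBT}, because $H_2(X)\cong H_1(U)\ne0$.
So the difference between the two versions of the conjecture is already visible at a single singular point.

Our construction gives no example of odd dimension, and we leave the following case open.

\begin{quest} \label{Odd}
Does every normal orientable Witt space of odd dimension satisfy the upper bound theorem?
\end{quest}

\end{document}
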